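\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{Optimal block size for sparse semidefinite programs via treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a polylogarithmic factor, how far the cone constraint of a sparse semidefinite program (SDP) can be decomposed. For a sparsity pattern of treewidth $w$, chordal decomposition gives blocks of order $w+1$. We show that, for every such pattern, every exact reformulation of the cone has a block of rank at least $w/\mathrm{polylog}(w)$. This holds even if the reformulation uses arbitrarily many auxiliary variables, arbitrarily many blocks, and arbitrary symmetric cones. The proof finds a fast Fourier transform in a face of the dual cone. For this, we introduce linear minors of graphs and show that a graph of treewidth $w$ contains every graph of size $w/\mathrm{polylog}(w)$ as a linear minor. For planar patterns, we determine the optimal block size up to a constant factor.
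\end{abstract}

\section{Introduction}

The cost of solving a semidefinite program (SDP) depends strongly on the order of its largest positive semidefinite (psd) block. Much of the work on structured SDPs therefore aims to replace one large block with many small ones. Symmetry reduction does this by decomposing an algebra into simple ideals \cite{PP}. Chordal decomposition does it by following a tree decomposition of the sparsity pattern \cite{FKMN,VA}. In this paper, we show that the second technique is nearly the best possible, for every pattern.

To make this precise, we must say which reformulations compete. Permenter and Parrilo \cite{PP} restrict an SDP to an admissible Jordan subalgebra, and they prove that their algorithm gives the best block structure among such restrictions. A much larger class consists of all \emph{lifts} \cite{GPT}, which may also introduce new variables. Lifts can be surprisingly strong. For instance, a spectrahedral cone with smooth boundary has a lift with blocks of order two, whatever the order of its defining matrices \cite{Sch}. One might hope that lifts also get around the main limitation of chordal decomposition, which is that very sparse patterns can have large treewidth. We prove that they do not (Theorem~\ref{thm:main}).

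The proof has an algebraic part and a combinatorial part. In the first, we show that faces of the psd-completable cone can carry out linear computations. A face that computes a Fourier transform projects onto the cone of nonnegative trigonometric polynomials, which needs large blocks. In the second, we show that any graph of large treewidth has room for such a computation. Graph minors are too weak for this, since a planar graph has no room for crossing wires. Linear relations do allow wires to cross, and we use them to prove a near-linear analogue of the grid-minor theorem in which the target graph is arbitrary (Theorem~\ref{thm:universal}).

The paper has the following structure. Section~\ref{sec:prelim} gives background and states the main result. Section~\ref{sec:linear} introduces linear minors and reduces the main result to a statement about graphs. Section~\ref{sec:universal} proves that statement. Section~\ref{sec:examples} gives sharper bounds for special families. Proofs of some standard lemmas are in the appendix.

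\section{Preliminaries}\label{sec:prelim}

\subsection{Lifts over symmetric cones}

Every symmetric cone is a product $K_1\times\cdots\times K_q$, where $K_i$ is the cone-of-squares of a simple Euclidean Jordan algebra \cite{FK}. We call the $K_i$ \emph{blocks}, and the rank of the algebra the \emph{rank} of the block. Real, complex and quaternion psd cones of order $k$ have rank $k$, and Lorentz cones have rank two.

\begin{defn}[Block size]
A \emph{lift} of a convex cone $\cC$ is a representation
\[
\cC=\pi\big((K_1\times\cdots\times K_q)\cap\cL\big),
\]
where $\pi$ is a linear map, $\cL$ is a subspace and the $K_i$ are blocks. The \emph{block size} $b(\cC)$ is the least $k\ge1$ for which $\cC$ has a lift with all ranks at most $k$. The number $q$ of blocks is unrestricted.
\end{defn}

This is Averkov's semidefinite extension degree \cite{Av}, with all symmetric cones allowed. For closed $\cC$, allowing affine $\cL$ changes nothing, since homogenization adds one block of rank one. We need two known facts, both proved in the appendix.

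\begin{lem}[Monotonicity]\label{lem:mono}
Intersecting with a subspace, taking a linear image, and passing to the dual cone do not increase the block size.
\end{lem}

\begin{lem}[Neighborly families \cite{Fa,Av,Sa}]\label{lem:ramsey}
Let $\gamma(t)\in\cC$ for all $t$ in an infinite set $I$. Suppose that for each $k$-element set $J\subseteq I$, some $f\in\cC^*$ vanishes at $\gamma(t)$ for $t\in J$ and is positive at $\gamma(t)$ for $t\notin J$. Then $b(\cC)\ge k+1$.
\end{lem}

\subsection{Sparse cones and chordal decomposition}

Let $G=(V,E)$ be a graph. A \emph{$G$-form} is a quadratic form on $\R^V$ that is a linear combination of the monomials $u_a^2$ for $a\in V$ and $u_au_b$ for $ab\in E$. Let $m_G(u)$ be the vector of these monomials. We define
\[
\cK_G:=\{\text{nonnegative $G$-forms}\},\qquad \cC_G:=\operatorname{cone}\{m_G(u):u\in\R^V\}.
\]
In matrix terms, $\cK_G$ consists of the psd matrices with pattern $G$, and $\cC_G$ consists of the partial matrices on $G$ with a psd completion. These cones are closed and dual to each other. They are the two cones of a primal-dual pair of SDPs with aggregate sparsity pattern $G$.

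The \emph{treewidth} $\tw(G)$ is one less than the smallest clique number of a chordal graph containing $G$. If $G$ is chordal, then every element of $\cK_G$ is a sum of psd matrices supported on cliques \cite{AHMR}. Hence, for every $G$,
\begin{equation}\label{eq:upper}
b(\cK_G)=b(\cC_G)\le \tw(G)+1 .
\end{equation}

\subsection{Optimality of chordal decomposition}

Our main result is that \eqref{eq:upper} is always nearly tight.

\begin{thm}[Block size of sparse cones]\label{thm:main}
There is an absolute constant $c_0$ such that every graph $G$ of treewidth $w\ge3$ satisfies
\[
\frac{w}{c_0(\ln w)^{c_0}}\ \le\ b(\cK_G)=b(\cC_G)\ \le\ w+1 .
\]
\end{thm}

\begin{rem}
The theorem concerns exact reformulations of the cone, that is, reformulations that are valid for all data with pattern $G$. Individual instances can of course be easier. We have not optimized $c_0$, and we do not know whether the polylogarithmic loss is necessary.
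\end{rem}

\subsubsection{Relationship with prior work}

Fawzi \cite{Fa} showed that the psd cone of order three has no second-order cone lift. Averkov \cite{Av} showed that the psd cone of order $k$ needs blocks of order $k$, and he also treated sums-of-squares cones. Saunderson \cite{Sa} extended the method to cones without long chains of faces. These results bound $b(\cK_G)$ from below by the clique number. We know of no stronger published bound for general $G$.

Several minor-monotone parameters measure ranks of psd matrices with pattern $G$, among them Colin de Verdi\`ere's parameter $\nu$ \cite{CdV} and the Gram dimension \cite{LV}. The behavior of $\cC_G$ under contraction, and the use of triangles to impose linear relations, are familiar from that literature. These two parameters, like the order of the largest clique minor, are $O(\sqrt{|V|+|E|})$. They therefore cannot give Theorem~\ref{thm:main} for sparse expanders, whose treewidth is linear in $|V|$.

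Our combinatorial argument borrows from work on disjoint paths: well-linked decompositions and grouping \cite{Ra,CKS}, clustering by a potential function \cite{An,Ch}, and the random splitting of a graph for the cut-matching game \cite{RZ}. The known general routing theorems allow paths to overlap \cite{Ch}. We need paths that meet only at places where a linear crossing can be built.

\section{Linear minors}\label{sec:linear}

We first describe subspaces of $\R^V$ that correspond to faces of $\cC_G$.

\begin{defn}[Reachable subspaces]
The space $\R^V$ is \emph{reachable}. If $U$ is reachable and a $G$-form $f$ is nonnegative on $U$, then the subspace $\{u\in U:f(u)=0\}$ is reachable.
\end{defn}

Intersections of reachable subspaces are reachable. When $f$ agrees on $U$ with the square of a linear form $\ell$, we say that we \emph{impose} the relation $\ell=0$. For instance, we can impose any linear relation on the vertices of a clique. We can also make $u$ constant on any connected set of vertices.

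\begin{defn}[Linear minors]
A graph $H$ is a \emph{linear minor} of $G$ if there are a reachable subspace $U\subseteq\R^{V(G)}$ and a surjective linear map $\sigma:U\to\R^{V(H)}$ such that, for every $H$-form $f$, the function $f\circ\sigma$ is the restriction of a $G$-form to $U$.
\end{defn}

\begin{prop}[Basic properties]\label{prop:basic}
Every minor is a linear minor, and a linear minor of a linear minor is a linear minor. If $H$ is a linear minor of $G$, then $b(\cC_H)\le b(\cC_G)$.
\end{prop}

\begin{proof}
A \emph{model} of a minor $H$ consists of disjoint connected \emph{branch sets}, one for each vertex of $H$, which are adjacent whenever the vertices are. Make $u$ constant on each branch set, and let $\sigma$ list these constants. This proves the first claim. The second holds because preimages under $\sigma$ of reachable subspaces are reachable, by induction.

For the third, let $\cC_G(U):=\operatorname{cone}\{m_G(u):u\in U\}$. A $G$-form that is nonnegative on $U$ is a linear functional that is nonnegative on $\cC_G(U)$. Its zero set in $\cC_G(U)$ is the cone of the next reachable subspace. Hence $\cC_G(U)$ is a linear section of $\cC_G$ whenever $U$ is reachable. By definition, some linear map sends $m_G(u)$ to $m_H(\sigma u)$ for all $u\in U$. So $\cC_H$ is a linear image of $\cC_G(U)$, and Lemma~\ref{lem:mono} applies.
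\end{proof}

\subsection{Small graphs with large block size}

The next result uses the representation of trigonometric polynomials by samples, as in \cite{LP}.

\begin{prop}[Fourier transforms]\label{prop:fft}
For each $k\ge2$, there is a graph $H_k$ with $O(k\log k)$ vertices and edges such that $b(\cC_{H_k})\ge k+1$.
\end{prop}

\begin{proof}
Let $N$ be the least power of two that exceeds $2k$. The fast Fourier transform evaluates a complex polynomial $p$ of degree at most $k$ at the $N$th roots of unity. After separating real and imaginary parts, it is a circuit with $2k+2$ real inputs and $O(k\log k)$ gates, each of which forms a real linear combination of two earlier values.

Let $H_k$ have a vertex for each input and each gate. Join each gate and its two arguments in a triangle, and impose the relation of the gate. The resulting reachable subspace $U$ is parametrized by $p$. At each root of unity, $|p|^2$ is the sum of the squares of two coordinates of $U$. Since $N\ge 2k+1$, these samples determine the trigonometric polynomial $|p(e^{it})|^2$ linearly. By the Fej\'er--Riesz theorem, the cone $\mathcal P_k$ of nonnegative trigonometric polynomials of degree at most $k$ is therefore a linear image of $\cC_{H_k}(U)$.

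Lemma~\ref{lem:mono} gives $b(\cC_{H_k})\ge b(\mathcal P_k)\ge b(\mathcal P_k^*)$. Now apply Lemma~\ref{lem:ramsey} to the point evaluations $\gamma(t)\in\mathcal P_k^*$, $t\in[0,2\pi)$, with $f(t)=\prod_{s\in J}(1-\cos(t-s))$.
\end{proof}

\subsection{Crossing wires in a grid}

The classical way to cross two wires uses three additions \cite{Mc}. Here it takes the following form.

\begin{prop}[Grids]\label{prop:grid}
The following statements hold.
\begin{enumerate}
\item Suppose $G$ contains a model of a grid with $m$ rows and at least $c_1m^3$ columns, where $c_1$ is an absolute constant. Let $Y\subseteq\R^m$ be any subspace. Then we can impose relations on the model so that $u$ is constant on each branch set, and the values on the first column range exactly over $Y$.
\item The complete graph on $m$ vertices is a linear minor of the $m\times(3m+1)$ grid.
\end{enumerate}
\end{prop}

\begin{proof}
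Make $u$ constant on each branch set, and let $v$ and $v'$ be the values on two consecutive columns. We can \emph{copy} row $i$ by imposing $v_i'=v_i$. If a neighboring row $j=i\pm1$ has been copied, we can instead impose $v_i'=\lambda v_i+\mu v_j$. Indeed, the products $v_i'v_i$, $v_iv_j$ and $v_i'v_j=v_i'v_j'$ all come from edges. Three such steps exchange neighboring rows:
\[
(x,y)\to(x+y,y)\to(x+y,x)\to(y,x).
\]
By Gaussian elimination, $O(m^3)$ steps realize any invertible linear map. Choose one that sends $Y$ to a coordinate subspace, and set the remaining coordinates of the last column to zero. This proves the first statement.

For the second, note that steps on disjoint pairs of rows can share a column. Odd-even transposition sorting reverses $m$ values in $m$ rounds of such exchanges. Every two values are neighbors at some time, so their product comes from an edge.
\end{proof}

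\subsection{Reduction to a statement about graphs}

The following theorem is proved in Section~\ref{sec:universal}.

\begin{thm}[Universality]\label{thm:universal}
There is an absolute constant $c_2$ such that every graph of treewidth $w\ge3$ contains, as a linear minor, every graph with at most $w/(c_2(\ln w)^{c_2})$ vertices and edges.
\end{thm}

Theorem~\ref{thm:main} follows. For large $w$, the graph $H_k$ is a linear minor of $G$ for some $k\ge w/(\ln w)^{O(1)}$. Propositions~\ref{prop:basic} and~\ref{prop:fft} then give $b(\cC_G)\ge k+1$. Bounded values of $w$ are covered by increasing $c_0$.

\section{Proof of Theorem~\ref{thm:universal}}\label{sec:universal}

We divide $G$ into clusters, the larger of which act as switches where wires can cross. We then find many networks in $G$ that meet only at switches and at a common set of hubs. Finally, we use these networks to build an expander as a linear minor.

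\subsection{Results from graph theory}

We write $\delta(S)$ for the set of edges leaving $S$. A graph has \emph{expansion} $a$ if $|\delta(S)|\ge a|S|$ for all $S$ containing at most half of the vertices. We use the following results.

\begin{enumerate}
\item[(T1)] \emph{Sparsifiers} \cite{CC15,Re}. A graph of treewidth $w$ has a connected minor with maximum degree at most three and $w^{O(1)}$ vertices, which contains a set $X_0$ of at least $w/(\ln w)^{O(1)}$ vertices satisfying
\begin{equation}\label{eq:linked}
|\delta(S)|\ge\min\{|X_0\cap S|,|X_0\setminus S|\}\quad\text{for all }S.
\end{equation}

\item[(T2)] \emph{Rooted grids.} A \emph{separation} is a pair $(A,B)$ of vertex sets that cover the graph, with no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. A \emph{tangle} of order $\tau$ selects a \emph{small} side of each separation of order less than $\tau$, so that no three small sides cover the graph.

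There is a polynomial $\tau(g)$ with the following property. Take a tangle of order $\tau(g)$ and a set $Z$ of at most $g$ vertices that is not contained in the small side of any separation of order less than $|Z|$. Then the graph has a model of the $g\times g$ grid in which the first $|Z|$ branch sets of the first column each contain one vertex of $Z$.

This is the theorem of Marx, Seymour and Wollan \cite{MSW}. Their proof starts from a grid of order $O(g^2)$ controlled by the tangle. The polynomial bound therefore follows from the polynomial grid theorem \cite{CC16}, in its form for tangles \cite{KTW}.

\item[(T3)] \emph{Cut-matching game} \cite{KRV}. On an even number $N$ of vertices, one player repeatedly names a bisection, and the other answers with a perfect matching across it. The first player can ensure that the union of the first $O(\log^2N)$ matchings has expansion $1/2$.

\item[(T4)] \emph{Minors of expanders} \cite{CN}. For an absolute constant $c_3$, a graph with $N$ vertices, expansion $a<1$ and maximum degree $\Delta$ contains as a minor every graph with at most $(a/\Delta)^{c_3}N/(c_3\log N)$ vertices and edges.
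\end{enumerate}

By (T1) and Proposition~\ref{prop:basic}, we may assume that $G$ is connected, has $n\le w^{O(1)}$ vertices and maximum degree at most three, and contains a set $X_0$ of \emph{terminals} as in (T1). Put $L:=\ln(3n)=O(\ln w)$. We may also assume that $w$ is large, so that $|X_0|$ exceeds any fixed power of $L$.

We need two elementary lemmas, whose proofs are in the appendix.

\begin{lem}[Splitting a tree]\label{lem:tree}
Let a tree have maximum degree at most $\Delta$, vertex weights in $[0,r]$, and total weight at least $r$. Then its vertices can be partitioned into subtrees with weights in $[r,(\Delta+2)r]$.
\end{lem}

\begin{lem}[Sampling edges]\label{lem:sample}
Let a multigraph have at most $n$ vertices and at least $\lambda$ edges in every cut. Retain each edge with probability at least $\rho$. Suppose each decision is a function of some members of a family of independent random variables, and shares variables with at most $\Delta$ other decisions. If $\lambda\ge100(\Delta+1)L/\rho$, then with probability at least $1-n^{-2}$, every cut retains at least a $\rho/(2\Delta+2)$ fraction of its edges.
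\end{lem}

\paragraph{Parameters.} For a large absolute constant $C$, set
\begin{gather*}
c:=\lceil CL^3\rceil,\qquad p:=\frac1{2c+2},\qquad \eta:=\frac{p^2}{CL},\qquad \alpha:=\frac{\eta}{6L},\qquad q:=\Big\lfloor\frac{12c}{\alpha}\Big\rfloor+1,\\
\tau:=\tau\big(\lceil c_1(2c)^3\rceil+2c\big),\qquad T:=\max\Big\{\frac{5q}{\eta},\ \frac{25(\tau+2c)}{\alpha}\Big\}.
\end{gather*}
One more parameter $D\ge2T$ is fixed in Step 4 of Section~\ref{sec:networks}, in terms of these. All parameters, and their reciprocals, are $L^{O(1)}$.

\subsection{Clusters}

Call a vertex set $A$ \emph{allowed} if $|\delta(A)|\le D$ and $A$ contains at most half of the terminals. By \eqref{eq:linked}, it then contains at most $|\delta(A)|$ terminals. Singletons are allowed. Among the partitions of $V$ into allowed sets, choose one that minimizes
\[
\sum_A F(|\delta(A)|),\qquad F(x):=x+\frac{\eta}{L}\,x\ln x,\qquad F(0):=0 .
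\]
Its parts are the \emph{clusters}. Contracting them gives a loopless multigraph $Q$, whose vertices we call \emph{nodes}. We identify each node with its cluster. A \emph{port} of a node $u$ is an end, in $u$, of an edge of $Q$, and $d(u)$ is the number of ports. For a set $S$ of nodes, $\vol(S):=\sum_{u\in S}d(u)$, and $e(S)$ is the number of edges of $Q$ inside $S$.

\begin{lem}[Properties of clusters]\label{lem:cluster}
The following statements hold.
\begin{enumerate}
\item If a cluster is split into parts with $a$ and $a'$ ports, at least $\alpha\min\{a,a'\}$ edges join the parts. Every cluster is connected.
\item If the union of a set $S$ of nodes is allowed, then $e(S)\le\eta\vol(S)$. This applies whenever $\vol(S)\le D$.
\item If $d(u)+d(v)\le D$, at most $\eta\min\{d(u),d(v)\}$ edges join $u$ and $v$.
\end{enumerate}
\end{lem}

\begin{proof}
For integers $0\le x<3n$, we have $1\le F(x+1)-F(x)\le2$.

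For the first statement, let $1\le a\le a'$, and let $e$ edges join the parts. We may assume $e\le a$, so that both parts are allowed. Minimality gives
\[
F(a+a')\le F(a+e)+F(a'+e)\le F(a)+F(a')+4e .
\]
Since $F(a+a')-F(a)-F(a')\ge(\eta/L)\,a\ln2$, we get $e\ge\alpha a$. Every component of a cluster has a port, because $G$ is connected. So a cluster has only one component.

Next, merge the nodes of $S$. The new cluster has $\vol(S)-2e(S)$ ports, so minimality gives
\[
2e(S)\le F(\vol S)-\sum_{u\in S}F(d(u))=\frac{\eta}{L}\sum_{u\in S}d(u)\ln\frac{\vol S}{d(u)} .
\]
The right side is at most $\eta\vol(S)$. If $S=\{u,v\}$ and $d(u)\le d(v)$, it is at most $(\eta/L)\,d(u)(L+1)$. Finally, a set with $\vol(S)\le D$ contains at most $D\le|X_0|/2$ terminals, so its union is allowed.
\end{proof}

\subsection{Switches}

Call a node a \emph{switch} if $d(u)\ge T$, and \emph{simple} otherwise. Using Lemma~\ref{lem:tree}, partition each switch into connected \emph{groups}, each with between $q$ and $5q$ ports. An \emph{element} is a simple node or a group. Each port belongs to exactly one element, and each element has at most $T$ ports. The \emph{value} of a port is the coordinate of $\R^V$ at the vertex where it lies.

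\begin{prop}[Crossing at a switch]\label{prop:switch}
Give labels to at most $2c$ ports of a switch, so that labeled ports in the same group have the same label. Then we can impose relations inside the switch whose only effect on these ports is that ports with equal labels have equal values.
\end{prop}

\begin{proof}
Work in the subgraph induced by the switch, which has $d\ge T$ ports. Call a vertex set \emph{light} if it has fewer than $T/4$ ports. In a separation $(A,B)$ of order $s$, at most $3s$ edges join $A\setminus B$ to $B$, and $A\cap B$ has at most $3s$ ports. By Lemma~\ref{lem:cluster}, one side has at most $6s/\alpha$ ports. If $s\le\tau+2c$, that side is light and the other is not.

Let $Y$ be the set of vertices at the labeled ports. Choose a separation $(A,B)$ of least order with $Y\subseteq A$ and $A$ light. Since $A=Y$ is a candidate, the set $Z:=A\cap B$ has at most $2c$ vertices, and $A$ has at most $12c/\alpha<q$ ports. So every group has a vertex outside $A$. Root a spanning tree of each group at such a vertex. From each vertex of $Y$, follow the tree toward the root until it first meets $Z$. These paths lie in $A$, meet $B$ only at their last vertices, and are disjoint for different groups. Make the values constant along them. Each vertex of $Z$ receives at most one label in this way.

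We claim that the light sides form a tangle of order $\tau$ in the subgraph induced by $B$. A separation $(A',B')$ of this subgraph, of order less than $\tau$, gives a separation $(A\cup A',B'\cup Z)$ of the switch, of order at most $\tau+2c$. So $A'$ or $B'$ is light. Three light sets cannot cover $B$, which has more than $3d/4$ ports. This proves the claim.

Suppose that $Z\subseteq A'$, where $A'$ is light and $(A',B')$ has order less than $|Z|$. Then $(A\cup A',B')$ is a separation of the switch of the same order. The set $A\cup A'$ has fewer than $T/2$ ports, so $B'$ is not light. Hence $A\cup A'$ is light, which contradicts the choice of $(A,B)$.

By (T2), there is a grid model in $B$ rooted at $Z$. Apply Proposition~\ref{prop:grid} to the subspace of $\R^Z$ in which vertices with equal labels have equal values.
\end{proof}

\subsection{Networks that meet only at switches}\label{sec:networks}

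This is the main step.

\begin{prop}[Separated networks]\label{prop:networks}
There are edge-disjoint subgraphs $Q_1,\dots,Q_c$ of $Q$, a set $X$ of at least $|X_0|/L^{O(1)}$ nodes (\emph{hubs}) contained in all of them, and $\theta\ge L^{-O(1)}$, such that:
\begin{enumerate}
\item every element that is not a hub meets edges of at most one $Q_j$;
\item every simple hub has degree one in each $Q_j$;
\item for every $j$ and every set $S$ of nodes of $Q_j$,
\[
|\delta_{Q_j}(S)|\ge\theta\min\{|X\cap S|,|X\setminus S|\}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use the indices $1,\dots,c$ as colors. For each color, we find connected pieces of large volume, called seeds, and short walks between them, called wires. We then sample the wires so that different colors do not collide.

\paragraph{Step 1: peeling.}
Call a node \emph{big} if $d(u)\ge D/2$. Big nodes are switches. List the big nodes, and then repeatedly append any node that has at least two thirds of its edges going to listed nodes. Call the appended nodes \emph{peeled}, and let $W$ be the set of nodes that are never listed. Each node of $W$ has more than a third of its edges inside $W$.

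At a peeled node, call the edges to earlier nodes \emph{downward}. Assign two downward edges as children to each other edge at that node, using no child twice. The descendants of a downward edge form a binary tree of distinct edges, whose leaves end at big nodes. Hence some branch reaches a big node within $O(L)$ steps. Fix a shortest branch for each downward edge. An edge has at most one parent, so it lies on only $O(L)$ of these branches.

\paragraph{Step 2: seeds.}
Independently, give each element in $W$ each of the colors $0,1,\dots,c$ with probability $p$, and no color with probability $1/2$. Color $0$ is reserved for hubs. Elements outside $W$ are uncolored.

Let $u\in W$ and $j\ge1$. Call an edge from $u$ to $W$ \emph{$j$-good at $u$} if its far element has color $j$ and, when $u$ is a switch, its near element does too. Nodes of $W$ are not big. By Lemma~\ref{lem:cluster}, each far element therefore meets at most $\eta d(u)$ edges of $u$. If $u$ is a switch, each near element meets at most $5q\le\eta d(u)$ of them.

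Apply the Chernoff bound first to the far elements and then to the near ones. Except with probability $2\exp(-p^2/(48\eta))=2\exp(-CL/48)$, at least $d(u)/K$ edges are $j$-good at $u$, where $K:=\lceil12/p^2\rceil$. With high probability this holds for all $u$ and $j$. For fixed $j$, this event depends only on which elements have color $j$.

Let $W_j$ be the graph whose nodes are the switches of $W$ and the simple nodes of color $j$, and whose edges are those with both elements of color $j$. A component $S$ of $W_j$ has
\[
e(S)\ge\frac{\vol(S)}{2K}>\eta\vol(S),
\]
so $\vol(S)>D$ by Lemma~\ref{lem:cluster}. Use Lemma~\ref{lem:tree} to split each component into trees of volume between $D$ and $(D+2)D$. The \emph{seeds of color $j$} are these trees together with the individual big nodes. They are disjoint, and each has volume between $D/2$ and $2D^2$.

\paragraph{Step 3: wires.}
Fix $j$. For each node $u$ and each edge $e$ at $u$, choose a walk $t(u,e)$ from $u$ to a seed, called a \emph{tail}, as follows.
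\begin{itemize}
\item If $u$ lies in a seed, the tail has length zero.
\item If $u$ is peeled, the tail is the branch of a downward edge at $u$. Each such branch is used at most twice, and the choice does not depend on $j$.
\item Otherwise, $u$ is a simple node of $W$ whose color is not $j$. The tail is a single $j$-good edge at $u$, each used at most $K$ times.
\end{itemize}
We form two types of \emph{wires}. For each edge $e=uv$ of $Q$, the walks $t(u,e)$, $e$ and $t(v,e)$ form a wire of the first type. For each node $u$ outside the seeds, place a multigraph of bounded degree and expansion one on its $d(u)$ tails. Each edge of this multigraph joins two tails into a wire of the second type.

Each wire has $O(L)$ edges, and each edge of $Q$ lies on at most $K_1=O(K+L)$ tails and wires of color $j$. Hence each wire shares an element with at most $\Lambda=O(cTK_1L)$ other wires, counting all colors. Note that $\Lambda$ does not depend on $D$.

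Let $\Gamma_j$ be the multigraph whose vertices are the seeds of color $j$ and whose edges are the wires. For a set $\cS$ of seeds, let $\hat S$ be the set of nodes with at least half of their tails ending in $\cS$. A tail \emph{dissents} if it starts in $\hat S$ and ends outside $\cS$, or starts outside $\hat S$ and ends in $\cS$. Let $M(\cS)$ be the number of dissenting tails.

By expansion, at least $M(\cS)$ wires of the second type cross the cut $\cS$. Each edge of $\delta_Q(\hat S)$ has either a dissenting tail or a crossing wire of the first type. Therefore
\begin{equation}\label{eq:round}
|\delta_Q(\hat S)|+M(\cS)\le2\,|\delta_{\Gamma_j}(\cS)| .
\end{equation}

If $\cS$ is nonempty and proper, then $\hat S$ and its complement each contain a seed. One of them contains at most half of the terminals; call it $S'$. Either $|\delta_Q(S')|>D$, or Lemma~\ref{lem:cluster} gives
\[
|\delta_Q(S')|\ge(1-2\eta)\vol(S')\ge D/4 .
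\]
By \eqref{eq:round}, every cut of $\Gamma_j$ has at least $D/8$ edges.

\paragraph{Step 4: sampling.}
Set $D:=\lceil C'(\Lambda+T)^4L\rceil$, for a large absolute constant $C'$. Call a wire of color $j$ \emph{usable} if each of its elements is uncolored or has color $j$. A wire meets at most six elements in $W$.

Condition on the set of elements of color $j$, which determines $\Gamma_j$. The other elements of $W$ remain independent, and each is uncolored with probability at least $1/2$. So Lemma~\ref{lem:sample} applies with $\rho=2^{-6}$ and $\Delta=\Lambda$. With high probability, for all $j$, the usable wires make up an $\Omega(1/\Lambda)$ fraction of every cut of $\Gamma_j$.

Now fix the coloring, and give all wires independent uniform priorities in $[0,1]$. \emph{Keep} a usable wire if its priority exceeds that of every other wire with which it shares an element. Apply Lemma~\ref{lem:sample} to the usable wires, with $\rho=1/(\Lambda+1)$ and $\Delta=\Lambda^2+\Lambda$. With high probability, for all $j$, the kept wires make up an $\Omega(\Lambda^{-4})$ fraction of every cut of $\Gamma_j$. No two kept wires share an element.

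\paragraph{Step 5: hubs.}
A node $u$ contains at most $d(u)$ terminals. If $u$ is peeled, send its terminals along distinct tails to big nodes. Leave all other terminals in place. Call the nodes that now hold terminals \emph{homes}.

A node holds at most $(1+K_1)D$ terminals, so there are at least $|X_0|/L^{O(1)}$ homes. For any set $S$ of nodes, at most $K_1|\delta_Q(S)|$ terminals have moved across the cut. By \eqref{eq:linked}, every set $X$ of homes satisfies
\begin{equation}\label{eq:homes}
\min\{|X\cap S|,|X\setminus S|\}\le(1+K_1)\,|\delta_Q(S)| .
\end{equation}

Let $X$ consist of the homes that are switches and the simple homes of color $0$. Simple homes lie in $W$, so with high probability $X$ contains at least a $p/2$ fraction of the homes. Fix an outcome in which all of the above events hold.

Let $Q_j$ consist of the seeds of color $j$, the kept wires of color $j$, and one tail of color $j$ from each simple hub. An element of color $j\ge1$ meets only $Q_j$, and an uncolored element meets at most one kept wire. An element of color $0$ meets no usable wire, so it meets only the chosen tails of a hub. This proves edge-disjointness and the first two statements.

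For the third, let $s:=|\delta_{Q_j}(S)|$, and let $\cS$ be the set of seeds contained in $S$. Seeds are connected in $Q_j$, so $S$ splits at most $s$ of them. A kept wire that crosses $\cS$ either uses an edge of $\delta_{Q_j}(S)$ or ends in a split seed. There are thus at most $K_1(1+2D^2)s$ such wires. By Step 4 and \eqref{eq:round},
\[
|\delta_Q(\hat S)|+M(\cS)\le L^{O(1)}s .
\]

Consider a hub that lies in exactly one of $S$ and $\hat S$. If it is a switch, it lies in a seed, and this seed is split. If it is simple, its chosen tail lies in $\delta_{Q_j}(S)$, ends in a split seed, or dissents. So there are at most $L^{O(1)}s$ such hubs. Applying \eqref{eq:homes} to $\hat S$ proves the third statement.
\end{proof}

\subsection{Building an expander}

We first pass to a set of hubs that can be joined by node-disjoint paths. Put $r:=\lceil D/\theta\rceil$. By Proposition~\ref{prop:networks}, all hubs lie in one component of $Q_j$. Split this component into disjoint connected \emph{parts}, each with between $r$ and $(D+2)r$ hubs. Do this for every $j$.

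Greedily choose $X^*\subseteq X$ with at most one hub in each part of each $Q_j$, and discard one hub if needed to make $N:=|X^*|$ even. Then
\[
N\ge \frac{|X|}{c(D+2)r}-1\ge\frac{w}{L^{O(1)}} .
\]

\begin{lem}[Disjoint paths]\label{lem:paths}
Let $A,B\subseteq X^*$ be disjoint sets of size $s$. Then each $Q_j$ contains at least $s/2$ node-disjoint paths from $A$ to $B$.
\end{lem}

\begin{proof}
Otherwise, by Menger's theorem, a set $Z$ of fewer than $s/2$ nodes meets all such paths. Let $S$ be the set of nodes that can be reached from $A\setminus Z$ in $Q_j-Z$. More than $s/2$ of the parts that meet $A$ avoid $Z$, and these lie in $S$. More than $s/2$ of the parts that meet $B$ avoid $Z$, and these are disjoint from $S$. Hence $|\delta_{Q_j}(S)|\ge\theta rs/2\ge Ds/2$. But all of these edges meet $Z$, so there are fewer than $Ds/2$ of them.
\end{proof}

Now play the cut-matching game (T3) on $X^*$. To answer a bisection, apply Lemma~\ref{lem:paths} repeatedly to the unmatched hubs, each time in a new network $Q_j$. This gives a perfect matching using $O(L)$ networks, so $c$ networks suffice for the whole game.

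After merging parallel edges, we obtain a graph $H^*$ on $X^*$ with maximum degree $O(L^2)$ and expansion $\Omega(L^{-2})$. Each edge of $H^*$ is represented by a path in some $Q_j$, and paths in the same $Q_j$ are node-disjoint.

We claim that $H^*$ is a linear minor of $G$. Orient each path. For a path from $a$ to $b$, give its first port the label $a$, and all its other ports the label $b$.

A simple node that is not a hub lies on at most one path, and a simple hub occurs only as an endpoint. So each simple node sees at most one label. A switch lies on at most one path from each network, and so has at most $2c$ labeled ports. Labeled ports in the same group belong to the same network, hence to the same path, and so have the same label.

Impose the following relations:
\begin{itemize}
\item the values are constant on each simple node;
\item in each switch, the relations of Proposition~\ref{prop:switch} hold;
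\item on each path, every edge except the first has equal values at its two ends.
\end{itemize}
On the resulting reachable subspace, all ports with label $a$ have a common value $\sigma_a$. The values $\sigma_a$, $a\in X^*$, can be prescribed freely. Each $\sigma_a^2$ comes from a vertex of $G$. For each edge $ab$ of $H^*$, the product $\sigma_a\sigma_b$ comes from the first edge of its path. This proves the claim.

By (T4), every graph with at most $N/L^{O(1)}$ vertices and edges is a minor of $H^*$, and hence a linear minor of $G$. Since $L=O(\ln w)$, Theorem~\ref{thm:universal} follows.\qed

\section{Examples}\label{sec:examples}

For several families of patterns, the results of Section~\ref{sec:linear} give sharper bounds directly. We use the fact that the psd cone of order $m$ has block size $m$ \cite{Av}. This follows from Lemma~\ref{lem:ramsey}, applied to $\gamma(t)=v(t)v(t)^T$ with $v(t)=(1,t,\dots,t^{m-1})$.

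\subsection{Chordal patterns and small treewidth}

If $G$ is chordal or has treewidth at most three, then it has a complete minor on $\tw(G)+1$ vertices. By Proposition~\ref{prop:basic} and \eqref{eq:upper},
\[
b(\cK_G)=\tw(G)+1 .
\]
So chordal decomposition is exactly optimal for these patterns. In particular, $\cK_G$ has a second-order cone lift if and only if $G$ is a forest.

\subsection{Planar patterns}

Fix a graph $H$. A graph of treewidth $w$ with no $H$ minor has a grid minor of order $\Omega_H(w)$ \cite{DH}. By Proposition~\ref{prop:grid}, it has a complete linear minor of order $\Omega_H(w)$. Hence
\[
b(\cK_G)=\Theta_H(\tw(G)+1).
\]
This covers all planar patterns. For instance, the five-point stencil on an $m\times m$ grid has block size $\Theta(m)$, although it has no triangles and no complete minor on five vertices.

\subsection{Expanders}

Let $G$ be a cubic graph on $n$ vertices whose expansion is bounded below by a positive constant. By (T4), it contains $H_k$ as a minor for some $k=\Omega(n/\log^2n)$. Hence
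\[
b(\cK_G)=\Omega(n/\log^2n).
\]
The matrices in this cone have at most four nonzero entries in each row. Even so, every lift has a block of nearly the original order.

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:mono}}

Sections and images are handled by changing $\cL$ and $\pi$. For duals, let $\cC=\pi(K\cap\cL)$. A face of a block is a block of no larger rank, or is zero \cite{FK}. We may therefore replace $K$ by its smallest face containing $K\cap\cL$, and work in the span of that face. Then $\cL$ meets the interior of $K$, and self-duality gives $(K\cap\cL)^*=K+\cL^\perp$. Hence
\[
\cC^*=\{y:\pi^*y-S\in\cL^\perp\text{ for some }S\in K\}.
\]
Writing $y$ as a difference of nonnegative vectors gives a lift whose new blocks have rank one.\qed

\subsection{Proof of Lemma~\ref{lem:ramsey}}

We follow \cite{Av,Sa}. Suppose $\cC=\pi(K\cap\cL)$, where all blocks have rank at most $k$. Choose $Y(t)\in K\cap\cL$ with $\pi Y(t)=\gamma(t)$. For a finite set $J$, let $Y_i(J)$ be the component of $\sum_{t\in J}Y(t)$ in block $i$. By Ramsey's theorem, we may shrink $I$ to an infinite set on which the rank of $Y_i(J)$, for $|J|\le k+1$, depends only on $i$ and $|J|$.

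Fix $J\subseteq I$ with $|J|=k$, and fix $s\in I\setminus J$. For each $i$, the ranks for sets of sizes $1,\dots,k+1$ are nondecreasing and at most $k$. So either the first is zero, or two consecutive ranks agree. Nested faces of equal rank coincide. In both cases, $Y_i(\{s\})$ therefore lies in the face generated by $Y_i(J)$.

It follows that $\sum_{t\in J}Y(t)-\varepsilon Y(s)\in K\cap\cL$ for small $\varepsilon>0$. The functional $f$ associated with $J$ is negative on the image of this point under $\pi$, a contradiction.\qed

\subsection{Proof of Lemma~\ref{lem:tree}}

Root the tree. Remove a minimal rooted subtree of weight at least $r$; its weight is at most $(\Delta+1)r$. Repeat while the remaining weight is at least $r$. Add any remainder to the last subtree removed, which is adjacent to it.\qed

\subsection{Proof of Lemma~\ref{lem:sample}}

This is Karger's argument \cite{Ka}. A cut with $x\lambda$ edges contains at least $x\lambda/(\Delta+1)$ edges whose decisions use pairwise disjoint sets of variables. By the Chernoff bound, it retains less than the stated fraction with probability at most
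\[
\exp\Big(-\frac{\rho x\lambda}{8(\Delta+1)}\Big)\le n^{-12x}.
\]
For each integer $i\ge1$, at most $n^{4(i+1)}$ cuts have $i\le x<i+1$ \cite{Ka}. Summing over $i$ proves the lemma.\qed

\end{document}
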